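\documentclass{article}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Symplectic low-regularity integrators preserving all conservation laws of the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The cubic Schr\"odinger equation on the circle has a symplectic flow and an infinite hierarchy of conservation laws. Existing low-regularity integrators retain only a small part of this structure. We construct one-step methods of every even order that are symplectic and symmetric and that preserve the mass, the momentum, the energy and the rest of the hierarchy exactly. They are defined for all $L^2$ data, in the focusing and the defocusing case, under a step-size restriction that depends on the data only through the mass. For data in $H^s$, with any $s>0$, we determine their rate of convergence and prove that the error grows at most linearly for all time. No smallness or nondegeneracy assumption is needed. A symplectic variant with the same invariants reaches every order below one in $L^2$ for data in the energy space. In contrast, in dimension two or higher no method with a nonconstant rational stability function is both symplectic and energy preserving.
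\end{abstract}

\section{Introduction}
This paper concerns the time integration of the cubic nonlinear Schr\"odinger equation (NLSE)
\begin{equation}\label{eq:nlse}
\partial_tu=i\partial_x^2u-i\varepsilon|u|^2u,\qquad u(0)=u_0,\qquad x\in\T=\R/2\pi\Z .
\end{equation}
Any real $\varepsilon\ne0$ is allowed. The equation is globally well posed in $L^2$ \cite{Bourgain}. Its flow is symplectic and conserves
\[
\M(u)=\int_\T|u|^2\,dx,\qquad \E(u)=\frac12\int_\T\Big(|\partial_xu|^2+\frac\varepsilon2|u|^4\Big)dx,
\]
which are two members of an infinite hierarchy of conserved quantities \cite{ZS}.

Low-regularity integrators \cite{OS,BS} approximate rough solutions of \eqref{eq:nlse}. A benchmark is first-order convergence in $L^2$ for $H^1$ data \cite{LW,Ruff}, and further gains appear in \cite{CLWY,LWW}. The known symmetric and symplectic versions \cite{AB,MS} do not conserve the energy exactly. Jin and Maierhofer \cite{JM} recently enforced exact conservation of mass and energy by relaxation, and they point to the preservation of multiple invariants as a direction for research. Their analysis holds in every dimension. It requires small $\varepsilon$, a spectral nondegeneracy condition and data in $H^{s+2}$ with $s>1$, and its error constant is exponential in time. Mass, energy and momentum are conserved by the finite element methods of \cite{ALTZ}. For general Hamiltonian systems there are well-known obstructions to combining such conservation with symplecticity \cite{GM,CFM}.

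The main reason to preserve structure is accuracy over long times. Linear growth of the error is known for integrable ordinary differential equations \cite{HLW} and near solitary waves \cite{DS}. For large data in \eqref{eq:nlse}, symplecticity alone does not give it. Feng and Wu \cite{FW} show that the leading error of Strang splitting can grow quadratically in the defocusing case, and they obtain exponential lower bounds in the focusing case. Alama Bronsard, Chen and Dolbeault \cite{ACD} proved linear growth for the Benjamin--Ono and Calogero--Sutherland equations. They use explicit solution formulas which, as they note, have no known counterpart for the NLSE.

\textbf{Key results.} For $\lambda\in\mathbb C$ with $|\Im\lambda|$ large, let
\[
B_\lambda(u)=u-\frac{2(\Im\lambda)\,\rho}{1-\frac\varepsilon2|\rho|^2},\qquad\text{where}\qquad \partial_x\rho=i\lambda\rho+u-\tfrac\varepsilon2\,\bar u\rho^2\quad\text{on }\T .
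\]
The simplest of our methods is
\[
u^{n+1}=-B_\lambda\big(B_{-\lambda}(u^n)\big),\qquad \lambda=\frac{1+i}{\sqrt\tau},
\]
and it has order two. For even $p$, a composition of $p$ such maps has order $p$. We prove the following.
\begin{enumerate}
\item The methods are symplectic and symmetric. They preserve the Zakharov--Shabat spectrum and the whole hierarchy of conservation laws exactly (Theorem~\ref{thm:structure}).
\item For every $u_0\in H^s$, $0\le r<s$, and \emph{all} times $t_n=n\tau$,
\[
\|u^n-u(t_n)\|_{H^r}\le C(1+t_n)\,\tau^{\,p\min\{1,\frac{s-r}{2p+2}\}}
\]
with $C$ independent of $n$ and $\tau$ (Theorem~\ref{thm:global}). This includes the unstable solutions of the focusing equation. Neither the rate nor the linear growth can be improved for these methods (Example~\ref{ex:sharp}). They also converge for all $L^2$ data.
\item Adding $O(\tau^{-1})$ further maps $B_\lambda$ per unit time keeps symplecticity, the invariants and the linear growth. For $H^1$ data it raises the order in $L^2$ to $p/(p+1)$, which is arbitrarily close to the benchmark above (Theorem~\ref{thm:corrected}).
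\item On $\T^d$ with $d\ge2$, no method with a nonconstant rational stability function is both symplectic and energy preserving (Proposition~\ref{prop:higher}).
\end{enumerate}
To our knowledge, these are the first error bounds for a time discretisation of \eqref{eq:nlse} that are linear in time for arbitrary data and all times. As in \cite{JM}, the space variable is not discretised in the analysis.

Several ingredients are known. The map $B_\lambda$ is the classical B\"acklund transformation \cite{Chen}. Reading it as a discrete time step goes back to Calogero, Degasperis, Chiu and Ladik (see \cite{Tsuchida}), and pairs of such steps are used for polygonal vortex filaments in \cite{PSW}. In finite dimensions, B\"acklund maps are known to be symplectic, to preserve the integrals and to lie on Hamiltonian flows \cite{KS,HKR,Zullo}. Proposition~\ref{prop:backlund} is a version of this fact on $L^2$. Rational approximation of the exponential is used to construct NLSE flows in \cite{KWXZ}. We compare flows by the commuting flow method of Killip and Vi\c{s}an \cite{KV}, and Lemma~\ref{lem:identities} is a periodic form of identities in \cite{HKV}. Our contribution is the arbitrary-order construction and its analysis at low regularity and over unbounded times, in particular the stability estimate of Proposition~\ref{prop:stability} and the correction of Section~\ref{sec:correction}.

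Section~\ref{sec:construction} defines the methods and Section~\ref{sec:structure} proves their geometric properties. Section~\ref{sec:convergence} contains the error analysis, and Section~\ref{sec:correction} the correction for rough data. Section~\ref{sec:sharp} treats sharpness and higher dimensions, and Section~\ref{sec:conclusions} concludes.

\section{Construction of the integrators}\label{sec:construction}
\subsection{Preliminaries and notation}
Integrals and norms $\|\cdot\|_r=\|\cdot\|_{L^r}$ over $\T$ use the normalised measure, and a prime on a function of $x$ denotes $\partial_x$. We set $\langle k\rangle=1+|k|$ and
\[
\|u\|_{H^s}^2=\sum_k\langle k\rangle^{2s}|\hat u_k|^2,\qquad \|u\|_W=\sum_k|\hat u_k| .
\]
Recall that $\|u\|_W^2\lesssim\|u\|_2\|u\|_{H^1}$ and that $H^s\subset W$ for $s>\frac12$. The Fourier multiplier with symbol $f(k)$ is $f(D)$, and $\Pi_L$ projects onto $|k|\le L$. The symplectic form is $\omega(v,w)=2\Im\int\bar vw$.

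We write $\phi_t$ for the flow of \eqref{eq:nlse}. From \cite{Bourgain} we use only that $\phi_t$ is a continuous map on $L^2$ which, for smooth data, gives the unique smooth solution.

Fix any $M_*>0$ and put
\[
\sigma=\varepsilon/2,\qquad \B=\{u\in L^2:\M(u)<M_*\},\qquad\kappa=1+80|\sigma|M_*,\qquad\Lambda=\{\lambda:|\Im\lambda|>\kappa\}.
\]
Constants may depend on $\varepsilon$, $M_*$, the order $p$ and the Sobolev exponents. They never depend on $\tau$ or on time.

\subsection{The B\"acklund map}
Let $R_\lambda=(\partial_x-i\lambda)^{-1}$, which has symbol $1/(i(k-\lambda))$. For $\lambda\in\Lambda$ and $y=|\Im\lambda|$ we have $\sum_k|k-\lambda|^{-2}\le y^{-2}+\pi/y\le5/y$. Hence
\begin{equation}\label{eq:resolvent}
\|R_\lambda w\|_2\le y^{-1}\|w\|_2,\qquad\|R_\lambda w\|_\infty\le\|R_\lambda w\|_W\le(5/y)^{1/2}\|w\|_2 .
\end{equation}

\begin{lemma}\label{lem:riccati}
For $u\in\B$ and $\lambda\in\Lambda$, the equation
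\begin{equation}\label{eq:riccati}
\rho'=i\lambda\rho+u-\sigma\bar u\rho^2
\end{equation}
has exactly one solution $\rho=\rho_\lambda(u)\in H^1$ with $|\sigma|\|\rho\|_\infty^2\le1$. It satisfies $|\sigma|\|\rho\|^2_\infty\le\frac14$, $\|\rho\|_\infty\le2\|R_\lambda u\|_\infty$ and
\begin{equation}\label{eq:rholip}
y^{1/2}\|\rho_\lambda(u)-\rho_\lambda(v)\|_\infty+y\|\rho_\lambda(u)-\rho_\lambda(v)\|_2\lesssim\|u-v\|_2 .
\end{equation}
It is holomorphic in $\lambda$. For $s\ge0$, the map $\rho_\lambda:H^s\cap\B\to H^{s+1}$ is smooth and bounded on bounded sets, locally uniformly in $\lambda$.
\end{lemma}
\begin{proof}
Let $\beta=(5/y)^{1/2}\|u\|_2$, so that $|\sigma|^{1/2}\beta\le\frac14$. On the set $|\sigma|\|\rho\|^2_\infty\le1$, the map
\begin{equation}\label{eq:fixedpoint}
\rho\mapsto R_\lambda(u-\sigma\bar u\rho^2)
\end{equation}
is bounded by $2\beta$ and has Lipschitz constant at most $2|\sigma|^{1/2}\beta\le\frac12$ in $L^\infty$. This gives existence, uniqueness, the two bounds and the dependence on $(u,\lambda)$. Subtracting the equations for $u$ and $v$ and using \eqref{eq:resolvent} gives the $L^\infty$ part of \eqref{eq:rholip}, and then the $L^2$ part. Higher regularity follows by iterating \eqref{eq:fixedpoint}, since $H^s\cdot H^j\subset H^{\min\{s,j\}}$ for $j\ge1$.
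\end{proof}

We define $B_\lambda(u)=u+i(\lambda-\bar\lambda)\rho/(1-\sigma|\rho|^2)$ with $\rho=\rho_\lambda(u)$.

\begin{lemma}\label{lem:inverse}
If $v=B_\lambda(u)$, then $\M(v)=\M(u)$ and $\rho_{\bar\lambda}(v)=\rho_\lambda(u)$. In particular, $B_\lambda$ is a diffeomorphism of $\B$ with inverse $B_{\bar\lambda}$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:riccati} gives $(|\rho|^2)'=-2(\Im\lambda)|\rho|^2+2(1-\sigma|\rho|^2)\Re(\bar u\rho)$. Therefore
\[
|v|^2-|u|^2=-2(\Im\lambda)\Big(\frac{|\rho|^2}{1-\sigma|\rho|^2}\Big)',
\]
and the mass is conserved. Moreover $v-\sigma\bar v\rho^2=u-\sigma\bar u\rho^2+i(\lambda-\bar\lambda)\rho$, so $\rho$ solves \eqref{eq:riccati} for the pair $(v,\bar\lambda)$.
\end{proof}

\subsection{The integrators}
Fix $m\ge1$ and put $p=2m$ and $q=2p+2$. Let $P(z)=\sum_{j=0}^m\binom mj\frac{(2m-j)!}{(2m)!}z^j$ be the numerator of the diagonal Pad\'e approximant of the exponential. Its zeros lie in $\Re z<0$, and $P(z)/P(-z)-e^z$ vanishes to order exactly $p+1$ at $0$ \cite[Sections IV.3--IV.4]{HW}. Thus $\zeta\mapsto P(i\zeta^2)$ has $2m$ zeros $\pm\zeta_1,\dots,\pm\zeta_m$, none of them real. We label them so that $\Im\zeta_j>0$. For
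\[
0<\tau<\tau_0:=\min\Big\{1,\ \kappa^{-2}\min_j(\Im\zeta_j)^2\Big\}
\]
the method is
\begin{equation}\label{eq:scheme}
u^{n+1}=\Psi_\tau(u^n),\qquad\Psi_\tau=(-1)^m\,B_{\lambda_1}\circ B_{-\lambda_1}\circ\dots\circ B_{\lambda_m}\circ B_{-\lambda_m},\qquad\lambda_j=\frac{\zeta_j}{\sqrt\tau},
\end{equation}
with $u^0=u_0$. The map $\Psi_{-\tau}$ is defined in the same way from $P(-i\zeta^2)$, that is, with $-\bar\lambda_j$ in place of $\lambda_j$. By Lemma~\ref{lem:inverse}, the iterates exist for all $n$ and all $u_0\in\B$.

\begin{remark}
A stage is computed by iterating \eqref{eq:fixedpoint}, which involves one Fourier multiplier and pointwise products. On the ball $\|\rho\|_\infty\le2\beta$ the contraction factor is at most $4|\sigma|\beta^2\lesssim\tau^{1/2}$, uniformly on $\B$. A bounded number of iterations therefore reaches any fixed power of $\tau$.
\end{remark}

\section{Preservation of the geometric structure}\label{sec:structure}
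We will show that $\Psi_\tau$ is the exact flow of a Hamiltonian that belongs to a large commuting family.

\subsection{Commuting flows}
For $u\in\B$ and $\lambda\in\Lambda$, set $\rho^*_\lambda=\overline{\rho_{\bar\lambda}}$ and
\[
g_\lambda=\frac{\rho_\lambda}{1-\sigma\rho_\lambda\rho_\lambda^*},\qquad g^*_\lambda=\frac{\rho^*_\lambda}{1-\sigma\rho_\lambda\rho_\lambda^*},\qquad\gamma_\lambda=\frac{1+\sigma\rho_\lambda\rho_\lambda^*}{1-\sigma\rho_\lambda\rho_\lambda^*},\qquad A_\lambda(u)=i\int\bar u\rho_\lambda .
\]
Note that $g_\lambda^*=\overline{g_{\bar\lambda}}$ and $\gamma=1+2\sigma\rho^*g=1+2\sigma\rho g^*$.

\begin{lemma}[Algebraic identities]\label{lem:identities}
For $\lambda,\mu\in\Lambda$,
\begin{gather}
g_\lambda'=i\lambda g_\lambda+u\gamma_\lambda,\qquad(g_\lambda^*)'=-i\lambda g_\lambda^*+\bar u\gamma_\lambda,\qquad\gamma_\lambda'=2\sigma(ug^*_\lambda+\bar ug_\lambda),\label{eq:gode}\\
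dA_\lambda(u)[w]=i\int(g_\lambda\bar w-g_\lambda^*w),\qquad\int(g_\mu g_\lambda^*-g_\mu^*g_\lambda)=0.\label{eq:dA}
\end{gather}
\end{lemma}
\begin{proof}
We have $(\rho^*)'=-i\lambda\rho^*+\bar u-\sigma u(\rho^*)^2$, and hence $(\rho\rho^*)'=(1-\sigma\rho\rho^*)(u\rho^*+\bar u\rho)$. The quotient rule gives \eqref{eq:gode}.

The variation $\dot\rho$ in the direction $w$ solves $\dot\rho'-i\lambda\dot\rho+2\sigma\bar u\rho\dot\rho=w-\sigma\rho^2\bar w$. Multiplying by $g^*$ and integrating by parts gives $\int\bar u\dot\rho=-\int g^*(w-\sigma\rho^2\bar w)$. Since $\rho+\sigma\rho^2g^*=g$, the formula for $dA_\lambda$ follows. Finally, \eqref{eq:gode} yields
\[
i(\mu-\lambda)(g_\mu g_\lambda^*-g_\mu^*g_\lambda)=\Big(g_\mu g_\lambda^*+g_\mu^*g_\lambda-\frac{\gamma_\mu\gamma_\lambda}{2\sigma}\Big)'.\qedhere
\]
\end{proof}

An \emph{admissible symbol} is a real function on $\R$ of the form
\[
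f(\xi)=c+\int\frac{d\nu(\lambda)}{\xi-\lambda},
\]
where $c\in\R$ and $\nu$ is a finite complex measure with compact support in $\Lambda$ that satisfies $\nu(\bar S)=\overline{\nu(S)}$. We associate with it
\[
H_f=c\M+\int A_\lambda\,d\nu(\lambda),\qquad X_f(u)=-icu+\int g_\lambda(u)\,d\nu(\lambda).
\]
Lemma~\ref{lem:expansion} will show that these depend only on $f$. We also define the closed set
\[
\Ocal(u)=\{v\in\B:\ \M(v)=\M(u),\ A_\lambda(v)=A_\lambda(u)\text{ for all }\lambda\in\Lambda\}.
\]
Its elements all have the same Zakharov--Shabat spectrum. Indeed, $\rho_\lambda=\psi_1/\psi_2$ for a Floquet solution of $\psi_1'=\frac{i\lambda}2\psi_1+u\psi_2$, $\psi_2'=\sigma\bar u\psi_1-\frac{i\lambda}2\psi_2$. So the Floquet discriminant, which is entire, equals $2\cos(\pi\lambda+2\pi\sigma A_\lambda)$ on $\Lambda$.

\begin{proposition}\label{prop:flows}
For admissible $f$, the field $X_f$ has a global flow $\phi^f_t$ on $\B$, which consists of symplectic diffeomorphisms and preserves each set $\Ocal(u)$. It restricts to a continuous flow on $H^s\cap\B$ for every $s\ge0$. Any two such flows commute, and $\phi_t^{f+h}=\phi_t^f\circ\phi_t^h$.
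\end{proposition}
\begin{proof}
By Lemma~\ref{lem:riccati}, $X_f$ is smooth and Lipschitz on $\B$. The symmetry of $\nu$ gives $\overline{X_f}=ic\bar u+\int g^*_\lambda\,d\nu$. Hence \eqref{eq:dA} shows that $dH_f[w]=\omega(X_f,w)$. The last identity in \eqref{eq:gode} gives $\int(ug^*_\lambda+\bar ug_\lambda)=0$. Together with \eqref{eq:dA}, this implies that $\M$ and all $A_\mu$ are constant along $X_f$. So the flow is global, and the Hamiltonians Poisson commute. Finally, $X_f(u)+icu$ gains one derivative by Lemma~\ref{lem:riccati}, which gives the statement on $H^s$ by induction.
\end{proof}

\begin{proposition}\label{prop:backlund}
Let $y>\kappa$ and $\theta_0,\theta_1\in\R$. Then $B_{\theta_1+iy}\circ B_{\theta_0-iy}=\phi_1^f$ for the admissible symbol
\begin{equation}\label{eq:segment}
f(\xi)=-\int_{\theta_0}^{\theta_1}\frac{2y}{(\xi-\theta)^2+y^2}\,d\theta .
\end{equation}
\end{proposition}
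\begin{proof}
\emph{Step 1: an identity.} Let $\rho=\rho_\lambda(u)$, $v=B_\lambda(u)$ and $z=\rho/(1-\sigma|\rho|^2)$, so that $v-u=i(\lambda-\bar\lambda)z$. Lemma~\ref{lem:inverse} gives
\begin{equation}\label{eq:rhov}
\rho'=i\bar\lambda\rho+v-\sigma\bar v\rho^2,\qquad\bar\rho'=-i\lambda\bar\rho+\bar v-\sigma v\bar\rho^2 .
\end{equation}
Therefore
\[
z'=\frac{\rho'+\sigma\rho^2\bar\rho'}{(1-\sigma|\rho|^2)^2}=i\bar\lambda z-\sigma\bar\rho z(v-u)+v(1+2\sigma\bar\rho z).
\]
Multiplying by $i(\lambda-\bar\lambda)$, we obtain
\begin{equation}\label{eq:bt}
(v-u)'=i\lambda v-i\bar\lambda u+\sigma\bar\rho\,(v^2-u^2).
\end{equation}

\emph{Step 2: differentiation in $\lambda$.} Keep $u$ fixed. The Wirtinger derivative $\partial_\lambda$ annihilates $u$, $\bar\lambda$ and $\bar\rho$. So by \eqref{eq:bt}, $w=-i\partial_\lambda v$ solves
\[
w'=i\lambda w+v(1+2\sigma\bar\rho w).
\]
Since $\bar\rho=\rho_\lambda^*(v)$, the function $g_\lambda(v)$ solves the same equation by \eqref{eq:gode}. The map $w\mapsto R_\lambda(2\sigma v\bar\rho w)$ has norm at most $\frac14$ on $L^\infty$, so the two solutions agree. Applying $\partial_\lambda$ to the second equation in \eqref{eq:rhov} now gives $\partial_\lambda\bar v=i\bar\rho+i\sigma\bar\rho^2g_\lambda(v)=ig_\lambda^*(v)$. Thus
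\[
\partial_\lambda v=ig_\lambda(v),\qquad\partial_{\bar\lambda}v=-ig_{\bar\lambda}(v).
\]

\emph{Step 3: integration.} The curve $v(\theta)=B_{\theta+iy}(B_{\theta_0-iy}(u))$ satisfies $v(\theta_0)=u$ and $\partial_\theta v=X_{f_\theta}(v)$, where
\[
f_\theta(\xi)=\frac i{\xi-\theta-iy}-\frac i{\xi-\theta+iy}=-\frac{2y}{(\xi-\theta)^2+y^2}.
\]
The fields $X_{f_\theta}$ commute, so $v(\theta_1)$ is the time-one flow of their integral applied to $u$.
\end{proof}

\subsection{Multilinear estimates}
We write $f[\xi_0,\dots,\xi_j]$ for divided differences.

\begin{lemma}\label{lem:expansion}
For admissible $f$ and $u\in\B$,
\[
X_f(u)=-if(D)u+\sum_{l\ge1}X_f^{(l)}(u),\qquad H_f(u)=\sum_kf(k)|\hat u_k|^2+\sum_{l\ge1}H_f^{(l)}(u),
\]
where $H_f^{(l)}=\omega(X_f^{(l)},u)/(2l+2)$. The $k$th Fourier coefficient of $X^{(l)}_f(u)$ is a sum of at most $C^l$ expressions
\begin{equation}\label{eq:terms}
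\pm i\sigma^l\sum_{k_0-k_1+\dots+k_{2l}=k}f[\xi_0,\dots,\xi_{2l}]\;\hat u_{k_0}\overline{\hat u_{k_1}}\cdots\hat u_{k_{2l}} .
\end{equation}
The nodes $\xi_j$ are linear forms in the $k_i$, independent of $f$, with coefficients in $\{0,\pm1\}$. Each $k_i$ is a node or equals $\xi+\xi'-\xi''$ for three nodes. In particular,
\begin{equation}\label{eq:cubic}
\widehat{X_f^{(1)}(u)}_k=-i\sigma\sum_{k_0-k_1+k_2=k}\big(f[k_0,k,k_2]+f[k_0,k_1,k_2]\big)\hat u_{k_0}\overline{\hat u_{k_1}}\hat u_{k_2}.
\end{equation}
\end{lemma}
\begin{proof}
Iterate $\rho=R_\lambda(u-\sigma\bar u\rho^2)$ and $\rho^*=R_{-\lambda}(\bar u-\sigma u(\rho^*)^2)$, and insert the results in $g=\sum_j\sigma^j\rho^{j+1}(\rho^*)^j$. The terms of $\rho$ and $\rho^*$ are indexed by binary trees, so the number of terms grows exponentially in the degree. Their $W$ norms are majorised by the power series solution of $x=\beta(1+|\sigma|x^2)$, which converges with $|\sigma|x^2\le\frac14$. Hence all series converge absolutely, uniformly on $\Lambda$.

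Each factor $u$ or $\bar u$ comes with one resolvent, whose symbol is $\pm1/(i(\xi-\lambda))$. Here $\xi$ is the frequency of the argument for $R_\lambda$, and its negative for $R_{-\lambda}$. At a leaf the node is $k_i$. At an inner vertex whose children have nodes $\xi,\xi'$, it is $\xi+\xi'-k_i$. It remains to integrate in $\lambda$, using
\[
\int\prod_{j=0}^{2l}\frac1{\xi_j-\lambda}\,d\nu(\lambda)=f[\xi_0,\dots,\xi_{2l}]\qquad(l\ge1).
\]
The cubic part of $g$ is $-\sigma R_\lambda(\bar u(R_\lambda u)^2)+\sigma(R_\lambda u)^2R_{-\lambda}\bar u$, which gives \eqref{eq:cubic}. The formula for $H_f^{(l)}$ is Euler's identity.
\end{proof}

For a polynomial $f$ only finitely many $l$ contribute, and we use these formulas to define $H_f$ and $X_f$. We put $I_j=H_{\xi^j}$. Then $I_0=\M$, $I_1=\sum k|\hat u_k|^2$ is the momentum, $I_2=2\E$, and $X_{\xi^2}$ is the right-hand side of \eqref{eq:nlse}. In \eqref{eq:terms} we write $k_*=\max_i|k_i|$.

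\begin{lemma}\label{lem:multilinear}
Let $f$ be the sum of an admissible symbol and a polynomial. Suppose that for some $L\ge1$ and $\theta\ge0$,
\begin{equation}\label{eq:symbolclass}
|f^{(j)}(\xi)|\le j!\,(C_0/L)^j\,(|\xi|/L)^{(\theta-j)_+}\qquad(j\ge2,\ \xi\in\R).
\end{equation}
Let $l\ge1$, $r\ge0$ and $b=(\theta-2l)_+$. Then the divided differences in \eqref{eq:terms} are bounded by $C^lL^{-2l-b}\langle k_*\rangle^b$, and
\[
\|X_f^{(l)}(u)\|_{H^r}\le C^lL^{-2l-b}\|u\|_W^{2l}\|u\|_{H^{r+b}},\qquad|H_f^{(l)}(u)|\le C^lL^{-2l-b}\|u\|_W^{2l}\|u\|_{H^{b/2}}^2 .
\]
The constant $C$ depends only on $\sigma,C_0,\theta$ and $r$.
\end{lemma}
\begin{proof}
The nodes and $k$ have modulus at most $(2l+1)k_*$, and $f[\xi_0,\dots,\xi_{2l}]$ is an average of $f^{(2l)}/(2l)!$ over the convex hull of the nodes. This gives the first claim. For $X_f^{(l)}$, put the weight $\langle k_*\rangle^{r+b}$ on the largest input and use Young's inequality. In $H_f^{(l)}$, a second one of the $2l+2$ frequencies has modulus at least $k_*/(2l+1)$, so the weight can be shared equally between two factors.
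\end{proof}

We will apply the lemma to $f=G(\cdot/L)$, where $G$ vanishes to an integer order $J$ at $0$. If $|G^{(j)}|\le j!\,C^j$ on $\R$ for all $j\ge J$, then Taylor's formula gives \eqref{eq:symbolclass} with $\theta=J$. If this bound holds for all $j\ge2$, then \eqref{eq:symbolclass} holds for every $\theta\in[0,J]$. In both cases $C_0$ is independent of $L$.

\subsection{Conservation laws and uniform Sobolev bounds}
The next lemma follows the approach of \cite{KVZ,KT}. Let $Q_L(v)=\sum_k\frac{k^2}{k^2+L^2}|\hat v_k|^2$.

\begin{lemma}\label{lem:apriori}
Let $u\in\B$ and $v\in\Ocal(u)$.
\begin{enumerate}
\item[(i)] For $L>\kappa$ we have $Q_L(v)\le Q_L(u)+C/L$.
\item[(ii)] If $s>0$ and $\|u\|_{H^s}\le R$, then $\|v\|_{H^s}\le C(s,R)$.
\item[(iii)] If $u$ is smooth, then $I_j(v)=I_j(u)$ for all $j$, and $\|v\|_{H^J}\lesssim1+\|u\|_{H^J}$ for every integer $J\ge1$.
\end{enumerate}
\end{lemma}
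\begin{proof}
\emph{Step 1: low regularity.} For $L>\kappa$, the symbol $\chi_L(\xi)=\prod_{j=1}^J\xi^2/(\xi^2+j^2L^2)$ is admissible, with point masses of size $O(L)$ at $\pm ijL$. Write $H_{\chi_L}=Q_{L,J}+\mathcal R_L$, where $Q_{L,J}$ is the quadratic part. The remaining part of $A_\lambda(v)$ is $-i\sigma\int\bar vR_\lambda(\bar v\rho^2)$. By \eqref{eq:resolvent} and Lemma~\ref{lem:riccati},
\begin{equation}\label{eq:remlow}
|\mathcal R_L(v)|\lesssim\max_{j,\pm}\|R_{\pm ijL}v\|_W^2\lesssim L^{-1-2r}\|v\|_{H^r}^2\qquad(0\le r<\tfrac12).
\end{equation}
Since $H_{\chi_L}(v)=H_{\chi_L}(u)$, the case $J=1$, $r=0$ is (i). For $0<s<J$ and fixed $L_1>\kappa$, the quantity
\[
\|v\|_2^2+\sum_{L\ge L_1\text{ dyadic}}L^{2s}Q_{L,J}(v)
\]
is equivalent to $\|v\|_{H^s}^2$. Thus \eqref{eq:remlow} with $r=0$ gives (ii) for $s<\frac12$. Using it again with $r$ close to $\frac12$ gives (ii) for $s<1$.

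\emph{Step 2: induction.} Let $s\ge1$, and suppose that (ii) holds for $s-\frac12$. By Step 1, $\Ocal(u)$ is bounded in $W$. Apply Lemma~\ref{lem:multilinear} with $\theta=2s+1\le2J$. For $L\ge L_1(R)$ the sum over $l$ converges and gives $|\mathcal R_L|\le C(R)L^{-2s-1}$ on $\Ocal(u)$. Summing over dyadic $L$ proves (ii).

\emph{Step 3: smooth data.} By (ii), $v$ is smooth. Apply Lemma~\ref{lem:multilinear} to the real and imaginary parts of $G(\cdot/L)$, where
\[
G(\zeta)=\frac{(\zeta/i)^J}{\zeta-i}=\frac1{\zeta-i}+\sum_{j<J}\frac{\zeta^j}{i^{j+1}} .
\]
As $L\to\infty$ this gives
\begin{equation}\label{eq:asymptotic}
A_{iL}(v)=-\sum_{j<J}I_j(v)(iL)^{-j-1}+O(L^{-J-1}).
\end{equation}
Hence $I_j(v)=I_j(u)$. Finally, Lemma~\ref{lem:multilinear} with $L=1$, interpolation and the mass bound give
\[
\big|I_{2J}(v)-\|\partial_x^Jv\|_2^2\big|\lesssim\sum_{l=1}^J\|v\|_W^{2l}\|v\|_{H^{J-l}}^2\lesssim1+\|v\|_{H^J}^{2-1/J}.
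\]
The last claim follows by Young's inequality.
\end{proof}

By \eqref{eq:asymptotic}, the $I_j$ are the classical conserved quantities generated by the Riccati equation. We can now state the first main result.

\begin{theorem}[Structure preservation]\label{thm:structure}
Let $0<\tau<\tau_0$. Then $\Psi_\tau=\phi_\tau^{f_\tau}$ for an admissible symbol $f_\tau(\xi)=\tau^{-1}F(\sqrt\tau\,\xi)$. The function $F$ depends only on $m$, is bounded and holomorphic in a strip around $\R$, and satisfies
\begin{equation}\label{eq:F}
F(\zeta)=\zeta^2+c_*\zeta^{q}+O(\zeta^{q+2}),\qquad c_*\ne0 .
\end{equation}
Consequently:
\begin{enumerate}
\item[(i)] $\Psi_\tau$ is a symplectic diffeomorphism of $\B$, and $\Psi_{-\tau}=\Psi_\tau^{-1}$.
\item[(ii)] $u^n\in\Ocal(u_0)$ for all $n$. If $u_0\in H^{j/2}$, then $I_j(u^n)=I_j(u_0)$. In particular mass, momentum and energy are conserved.
\item[(iii)] If $s\ge0$ and $\|u_0\|_{H^s}\le R$, then $\sup_{n,\tau}\|u^n\|_{H^s}\le C(s,R)$.
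\end{enumerate}
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:flows} and~\ref{prop:backlund}, $(-1)^m\Psi_\tau$ is the time-one flow of $F_0(\sqrt\tau\,\xi)$, where
\[
F_0(\zeta)=-\sum_{j=1}^m\int_{-\Re\zeta_j}^{\Re\zeta_j}\frac{2\Im\zeta_j}{(\zeta-\theta)^2+(\Im\zeta_j)^2}\,d\theta .
\]
Evaluating the integrals gives
\[
e^{-iF_0(\zeta)}=\prod_j\frac{\zeta^2-\bar\zeta_j^2}{\zeta^2-\zeta_j^2}=(-1)^m\frac{P(-i\zeta^2)}{P(i\zeta^2)} .
\]
Put $F=F_0-F_0(0)$. The constant symbol $-F_0(0)$ contributes the factor $e^{iF_0(0)}=(-1)^m$, so $\Psi_\tau=\phi_\tau^{f_\tau}$. The Pad\'e property gives \eqref{eq:F}.

The pair $B_{-\bar\lambda_j}\circ B_{\bar\lambda_j}$ inverts $B_{\lambda_j}\circ B_{-\lambda_j}$, and all pairs commute. Hence the method is symmetric. The other statements follow from Proposition~\ref{prop:flows} and Lemma~\ref{lem:apriori}. Conservation of $I_j$ extends from smooth data by density, since $I_j$ is continuous on $H^{j/2}$ by Lemma~\ref{lem:multilinear}.
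\end{proof}

\section{Convergence analysis}\label{sec:convergence}
Two frequency scales occur. From now on,
\[
K=\tau^{-1/2},\qquad L=\tau^{-p/q}\le K,\qquad\text{so that}\quad\tau^pL^q=1 .
\]
Let $e_\tau(\xi)=f_\tau(\xi)-\xi^2$ and $\Ncal_\tau=\sum_{l\ge1}X^{(l)}_{e_\tau}$. The defect of the numerical vector field is then
\[
X_{f_\tau}-X_{\xi^2}=-ie_\tau(D)+\Ncal_\tau .
\]
By Theorem~\ref{thm:structure}, $|e_\tau(k)|\lesssim\tau^p|k|^q$. Moreover, $K^{-2}e_\tau$ satisfies \eqref{eq:symbolclass} at scale $K$ for every $\theta\in[0,q]$. Hence
\begin{equation}\label{eq:defect}
\|X^{(l)}_{e_\tau}(v)\|_{H^r}\le C^lK^{2-\max\{\theta,2l\}}\|v\|_W^{2l}\|v\|_{H^{r+(\theta-2l)_+}}\qquad(0\le\theta\le q).
\end{equation}

\begin{proposition}[Consistency]\label{prop:consistency}
There is $c_0>0$ such that the following hold for $v\in\B$ with $\|v\|_W\le c_0K$.
\begin{enumerate}
\item[(i)] If $s>\frac12$, $0\le r\le s$ and $\|v\|_{H^s}\le R$, then $\|\Ncal_\tau(v)\|_{H^r}\le C(R)\tau^{\min\{(s-r)/2,\,p\}}$.
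\item[(ii)] $\|\Ncal_\tau(v)\|_2\lesssim\tau^p(1+\|v\|_{H^q})$.
\end{enumerate}
\end{proposition}
\begin{proof}
For small $c_0$, the bounds \eqref{eq:defect} decrease geometrically once $2l\ge\theta$. For (i), take $\theta=2+\min\{s-r,2p\}$. For (ii), take $\theta=q$. When $2l\le q$, interpolation and the mass bound give
\[
\|v\|_W^{2l}\|v\|_{H^{q-2l}}\lesssim\|v\|_{H^q}^{(q-l)/q}\le1+\|v\|_{H^q}.\qedhere
\]
\end{proof}

For $s\le\frac12$ we also need stability in $L^2$, uniformly in $\tau$. The symbol $f_\tau$ is bounded, so dispersion is of no help at high frequencies. Instead we change variables, using transfer matrices over short intervals.

\begin{proposition}[Stability]\label{prop:stability}
Let $f$ be admissible with measure $\nu$, and put $[f]=\int|\Im\lambda|^{-3}\,d|\nu|$. Then
\[
\|\phi^f_t(u)-\phi_t^f(v)\|_2\le3e^{C[f]|t|}\|u-v\|_2\qquad(u,v\in\B).
\]
Moreover, $[f_\tau]\lesssim1$.
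\end{proposition}
\begin{proof}
The measure of $f_\tau$ has total variation $O(K^3)$ and is supported in $|\Im\lambda|\gtrsim K$. This gives the last claim. For the first we may assume $c=0$, since $c$ only generates a phase.

\emph{Step 1: new coordinates.} For $k\in\Z$ put
\[
u_k(x)=e^{-ikx}u(x),\qquad U_k=\begin{pmatrix}0&u_k\\\sigma\overline{u_k}&0\end{pmatrix}.
\]
Fix a small $\eta>0$. Let $Y(x,k)$ be the transfer matrix of $\psi'=U_k\psi$ from $x$ to $x+\eta$, and define
\[
Z_k(u)=\frac1\eta\int_\T Y_{12}(x,k)\,dx .
\]
Up to a power of $\sigma$, the nonzero entries of the $j$th term of the Picard series for $Y$ have the form
\[
\int_{x<x_j<\dots<x_1<x+\eta}w_1(x_1)\cdots w_j(x_j)\,e^{\pm ik(x_1-x_2+x_3-\cdots)}\,dx_1\cdots dx_j,\qquad w_i\in\{u,\bar u\}.
\]
Apply Bessel's inequality in $x_1$ and Minkowski's inequality in the other variables. For arbitrary $w_i$, the $\ell^2_k$ norm of this integral is then at most $C\eta^{(j-1)/2}\prod_i\|w_i\|_{L^2(x,x+\eta)}$. So for small $\eta$,
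\begin{equation}\label{eq:Y}
u\mapsto Y(x,\cdot)-I\quad\text{is bounded and Lipschitz from $\B$ to $\ell^2$, uniformly in $x$.}
\end{equation}
The term $j=1$ contributes $\hat u_k$ to $Z_k$, and the other terms have $j\ge3$. We have $\int_\T\|w\|^2_{L^2(x,x+\eta)}dx=\eta\|w\|_2^2$. By the Cauchy--Schwarz inequality in $x$, the $j$th term of $Z$ is therefore a multilinear map from $L^2$ to $\ell^2$ of norm at most $C^j\eta^{(j-1)/2}$. We fix $\eta=\eta(\sigma,M_*)$ so small that
\begin{equation}\label{eq:bilip}
\tfrac12\|u-v\|_2\le\|Z(u)-Z(v)\|_{\ell^2}\le\tfrac32\|u-v\|_2 .
\end{equation}

\emph{Step 2: evolution of the coordinates.} Suppressing $\lambda$, put $\alpha=1/(i(\lambda-k))$, $g_k=e^{-ikx}g_\lambda$, $g_k^*=e^{ikx}g_\lambda^*$ and
\[
V=\alpha\begin{pmatrix}-\gamma/2&g_k\\-\sigma g_k^*&\gamma/2\end{pmatrix}.\qquad\text{By \eqref{eq:gode},}\qquad V'-[U_k,V]=\begin{pmatrix}0&g_k\\\sigma g_k^*&0\end{pmatrix}.
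\]
Along $\phi^f_t$ we thus have $\partial_tU_k=\int(V'-[U_k,V])\,d\nu$. Let the superscripts $+$ and $-$ denote evaluation at $x+\eta$ and at $x$. Variation of constants gives $\partial_tY=\int(V^+Y-YV^-)\,d\nu$, and so
\[
\partial_tY_{12}=\int\alpha\Big(-\frac{\gamma^++\gamma^-}2Y_{12}+g_k^+Y_{22}-g_k^-Y_{11}\Big)d\nu .
\]
Also $Y'=U_k^+Y-YU_k^-$, which gives
\begin{equation}\label{eq:Yprime}
Y_{12}'=u_k^+Y_{22}-u_k^-Y_{11},\quad Y_{11}'=u_k^+Y_{21}-\sigma\overline{u_k^-}Y_{12},\quad Y_{22}'=\sigma\overline{u_k^+}Y_{12}-u_k^-Y_{21}.
\end{equation}
Now substitute $g_k=\alpha(g_k'-u_k\gamma)$, integrate by parts in $x$, and use $\int_\T Y_{12}'=0$. The result is
\begin{equation}\label{eq:Zode}
\partial_tZ_k=-if(k)Z_k+\frac1\eta\int\mathcal R_{\lambda,k}(u)\,d\nu(\lambda),
\end{equation}
where
\begin{align*}
\mathcal R_{\lambda,k}={}&-\alpha\int_\T\Big(\frac{\gamma^++\gamma^-}2-1\Big)Y_{12}+\alpha^2\int_\T\big(g_k^-Y_{11}'-g_k^+Y_{22}'\big)\\
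&+\alpha^2\int_\T\big(u_k^-(\gamma^--1)Y_{11}-u_k^+(\gamma^+-1)Y_{22}\big).
\end{align*}

\emph{Step 3: the remainder.} Let $y=|\Im\lambda|$, so that $|\alpha|\le1/y$. By \eqref{eq:rholip},
\[
\|\gamma-1\|_1\lesssim y^{-2},\qquad\|g\|_2\lesssim y^{-1},\qquad\|\gamma-1\|_\infty\lesssim y^{-1},
\]
and the Lipschitz constants with respect to $u$ obey the same bounds. By \eqref{eq:Yprime}, the first two integrals contain only off-diagonal entries of $Y$. Minkowski's inequality and \eqref{eq:Y} show that they contribute $O(y^{-3})$ in $\ell^2_k$. In the third integral write $Y_{jj}=1+(Y_{jj}-1)$. Parseval's identity for the first part and Minkowski's inequality for the second again give $O(y^{-3})$.

Changing one factor at a time, the same estimates give
\[
\|\mathcal R_{\lambda,\cdot}(u)-\mathcal R_{\lambda,\cdot}(v)\|_{\ell^2}\lesssim y^{-3}\|u-v\|_2 .
\]
As $f(k)$ is real, \eqref{eq:Zode}, \eqref{eq:bilip} and Gronwall's inequality finish the proof.
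\end{proof}

Stability will be needed only for $|t|\le1$ in the error bound. Over longer times the errors simply add up, because the flows commute.

\begin{theorem}[Global error]\label{thm:global}
Let $u_0\in\B$, $u(t)=\phi_t(u_0)$, and let $u^n$ be given by \eqref{eq:scheme}. If $\|u_0\|_{H^s}\le R$ and $0\le r<s$, then for all $0<\tau<\tau_0$ and all $n\ge0$,
\begin{equation}\label{eq:main}
\|u^n-u(t_n)\|_{H^r}\le C(1+t_n)\,\tau^{\,p\min\{1,\frac{s-r}{2p+2}\}},
\end{equation}
where $C$ depends only on $\varepsilon,M_*,p,r,s$ and $R$. For every $u_0\in\B$,
\begin{equation}\label{eq:L2}
\lim_{\tau\to0}\ \sup_{n\ge0}\frac{\|u^n-u(t_n)\|_2}{1+t_n}=0 .
\end{equation}
Moreover, $\phi_t$ preserves $\Ocal(u_0)$ and commutes with all flows $\phi^f$, in particular with $\Psi_\tau$.
\end{theorem}
\begin{proof}
For $0<\tau'\le\tau$ let $\Delta_t=\phi_t^{f_\tau-f_{\tau'}}$. This flow preserves $\Ocal(u_0)$, its vector field is $-i(e_\tau-e_{\tau'})(D)+\Ncal_\tau-\Ncal_{\tau'}$, and
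\begin{equation}\label{eq:difference}
\phi_t^{f_\tau}(u_0)-\phi_t^{f_{\tau'}}(u_0)=\Delta_t(v)-v,\qquad v=\phi_t^{f_{\tau'}}(u_0)\in\Ocal(u_0).
\end{equation}
We first assume that $\tau$ is small in terms of $R$.

\emph{Step 1: the case $s>\frac12$.} By Lemma~\ref{lem:apriori}, $\Ocal(u_0)$ is bounded in $H^s$. Let $\vartheta=\min\{1,(s-r)/q\}$. We have
\[
|e^{-it(e_\tau-e_{\tau'})(k)}-1|\lesssim(|t|\tau^p|k|^q)^\vartheta .
\]
Duhamel's formula and Proposition~\ref{prop:consistency}(i) give, for all $v\in\Ocal(u_0)$ and $t\in\R$,
\begin{equation}\label{eq:step1}
\|\Delta_t(v)-v\|_{H^r}\le C(|t|\tau^p)^\vartheta+C|t|\tau^{\min\{(s-r)/2,p\}}\le C(1+|t|)\tau^{p\vartheta}.
\end{equation}

\emph{Step 2: identification of the limit.} Let $u_0$ be smooth. By \eqref{eq:difference} and \eqref{eq:step1}, $\phi_t^{f_\tau}(u_0)$ converges as $\tau\to0$ in every $H^r$, locally uniformly in $t$. By Proposition~\ref{prop:consistency}, the limit solves \eqref{eq:nlse}. Density, Proposition~\ref{prop:stability} and the continuity of $\phi_t$ then give
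\begin{equation}\label{eq:limit}
\phi_t^{f_\tau}(u_0)\to\phi_t(u_0)\quad\text{in $L^2$, for all $u_0\in\B$ and $t\in\R$.}
\end{equation}
This proves the last assertion of the theorem. Letting $\tau'\to0$ in \eqref{eq:difference} and \eqref{eq:step1} proves \eqref{eq:main} for $s>\frac12$.

\emph{Step 3: rough data.} Put $\delta=(Q_L(u_0)+1/L)^{1/2}$. For $v\in\Ocal(u_0)$ and $v_L=\Pi_Lv$, Lemma~\ref{lem:apriori}(i) gives
\[
\|v-v_L\|_2+L^{-q}(1+\|v_L\|_{H^q})\lesssim\delta .
\]
By Lemma~\ref{lem:apriori}(iii), every $w\in\Ocal(v_L)$ satisfies $\|w\|_W^2\lesssim\|w\|_{H^1}\lesssim L$ and $1+\|w\|_{H^q}\lesssim L^q\delta$. For small $\tau$, Proposition~\ref{prop:consistency}(ii) therefore applies on $\Ocal(v_L)$, and
\[
\|\Delta_t(v_L)-v_L\|_2\lesssim\tau^pL^q\delta=\delta\qquad(|t|\le1).
\]
With Proposition~\ref{prop:stability}, this yields $\|\Delta_t(v)-v\|_2\lesssim\delta$ for $|t|\le1$, uniformly on $\Ocal(u_0)$. Since $\Delta_t$ is a group acting on $\Ocal(u_0)$, the triangle inequality gives $\|\Delta_t(v)-v\|_2\lesssim(1+|t|)\delta$ for all $t$. Letting $\tau'\to0$, we obtain
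\[
\|u^n-u(t_n)\|_2\lesssim(1+t_n)\,\delta .
\]
By dominated convergence $\delta\to0$, which is \eqref{eq:L2}. If $0<s\le\frac12$, then $\delta\le C(R)L^{-s}=C(R)\tau^{ps/q}$. This is \eqref{eq:main} for $r=0$, and the case $0<r<s$ follows by interpolation with Lemma~\ref{lem:apriori}(ii).

Finally, for $\tau$ bounded away from zero, \eqref{eq:main} holds because $u^n$ and $u(t_n)$ both lie in $\Ocal(u_0)$, which is bounded in $H^s$.
\end{proof}

\section{A structure-preserving correction for rough data}\label{sec:correction}
As $p$ grows, the order in \eqref{eq:main} approaches the classical value $(s-r)/2$. Resonance-based integrators do better. We now pass this barrier without giving up symplecticity or any invariant. The leading error turns out to be a Fourier multiplier. It matters only at integer frequencies and only modulo $2\pi$, so few B\"acklund maps are needed to cancel it.

In this section we assume
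\[
s>\tfrac12,\qquad 2p\ge s+1,\qquad\text{and we put}\qquad a=\min\{s,1\},\qquad\delta=L^{-s-a}.
\]
Fix $R>0$ and $M_0<M_*$. Let $\mathcal S$ be the union of the sets $\Ocal(u_0)$ with $\|u_0\|_{H^s}\le R$ and $\M(u_0)=M_0$. It is bounded in $H^s$ and invariant under $\phi_t$ and all $\phi_t^f$. Constants may now depend on $R$, and $\tau$ is small in terms of $R$.

The first lemma uses a standard normal form argument, as in \cite{ET}. The resonant phase of the high frequencies is also exploited in \cite{CLWY}.

\begin{lemma}\label{lem:normalform}
Let $\Omega(k)=e_\tau(k)+2\sigma M_0\,e_\tau'[k,0]$. For $v\in\mathcal S$ and $0\le t\le1$,
\[
\|\phi_t^{f_\tau}(\phi_{-t}(v))-e^{-it\Omega(D)}v\|_2\lesssim\delta .
\]
\end{lemma}
\begin{proof}
Write $e=e_\tau$ and $w(t)=\phi_t^{f_\tau}(\phi_{-t}(v))\in\mathcal S$. By \eqref{eq:limit}, $w(t)$ is the limit of $\Delta_t(v)$ as $\tau'\to0$, in $H^r$ for every $r<s$. Hence $\partial_tw=-ie(D)w+\Ncal_\tau(w)$ holds for each Fourier coefficient.

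\emph{Step 1: negligible terms.} By \eqref{eq:defect} with $\theta=2+s+a$, the terms of $\Ncal_\tau(w)$ with $l\ge2$ sum to $O(K^{-s-a})$ in $L^2$. The cubic symbol $S=e[k_0,k,k_2]+e[k_0,k_1,k_2]$ satisfies
\[
|S|\lesssim\min\{1,k_*/K\}^{2p}\le(k_*/K)^{s+a}.
\]
Pair the cubic term with a function in $H^a$. Two of the four frequencies are at least $k_*/3$. We put $s$ derivatives on the largest input and $a$ on the other large frequency, and estimate the remaining two factors in $W\supset H^a$. This gives
\begin{equation}\label{eq:negative}
\|\Ncal_\tau(w)\|_{H^{-a}}\lesssim K^{-s-a}\le\delta .
\end{equation}
If $k_*\le L$, then $|S|\lesssim K^{-2p}L^{2p-s}k_*^s=L^{-s-2}k_*^s$. So any collection of cubic terms with $k_*\le L$ is $O(\delta)$ in $L^2$.

\emph{Step 2: resonant terms.} The terms of \eqref{eq:cubic} with $k_1\in\{k_0,k_2\}$ add up to
\[
-i\sigma\Big(2\sum_je'[k,j]\,|\hat w_j|^2-e''(k)|\hat w_k|^2\Big)\hat w_k .
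\]
We have $|e''(\xi)|\lesssim\min\{1,|\xi|/K\}^{2p}$ and $|e'''(\xi)|\lesssim K^{-1}\min\{1,|\xi|/K\}^{2p-1}$. Hence
\[
|e'[k,j]-e'[k,0]|\lesssim K^{-s-a}|j|^a(|k|+|j|)^s,\qquad|e''(k)||\hat w_k|^2\lesssim K^{-s-a}.
\]
As $a\le s$, the resonant terms equal $-i(\Omega-e)(D)w+O(\delta)$ in $L^2$. Note also that $\Omega-e$ is bounded.

\emph{Step 3: the remaining terms.} Define a trilinear map by
\[
\widehat{T(w_0,w_1,w_2)}_k=\sigma\sum_{\substack{k_0-k_1+k_2=k\\k_1\notin\{k_0,k_2\},\ k_*>L}}\frac{\hat w_{0,k_0}\overline{\hat w_{1,k_1}}\hat w_{2,k_2}}{(k_0-k_1)(k_2-k_1)} .
\]
For each $j$, even with absolute values inside the sum,
\begin{equation}\label{eq:T}
\|T(w_0,w_1,w_2)\|_2\lesssim\|w_j\|_{H^{-a}}\prod_{i\ne j}\|w_i\|_{H^a}.
\end{equation}
By symmetry it suffices to check $j\in\{0,1\}$. Then $\langle k_j\rangle^a\lesssim\langle k_{1-j}\rangle^a|k_0-k_1|$, so the weighted kernel is $O(|k_2-k_1|^{-1}\langle k_2\rangle^{-a})$. This is square summable in $(k_1,k_2)$, and the Cauchy--Schwarz inequality gives \eqref{eq:T}. In particular $\|T(w,w,w)\|_2\lesssim\|(I-\Pi_L)w\|_{H^{-a}}\lesssim\delta$.

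Subtracting from $e$ its linear interpolant at $k_0,k_2$ shows that
\[
e(k_0)-e(k_1)+e(k_2)-e(k)=-(k_0-k_1)(k_2-k_1)\,S .
\]
Thus the nonresonant cubic terms with $k_*>L$ cancel in the equation for $z=w+T(w,w,w)$. The new terms contain $\Ncal_\tau(w)$ in one argument of $T$, and they are $O(\delta)$ by \eqref{eq:negative} and \eqref{eq:T}. Altogether $\partial_tz=-i\Omega(D)z+O(\delta)$ in $L^2$. Duhamel's formula finishes the proof.
\end{proof}

Next we show that a symbol with poles at a fixed height acts almost linearly.

\begin{lemma}\label{lem:almostlinear}
There is $y=y(R)>\kappa$ with the following property. Suppose that $h$ is admissible and holomorphic in $|\Im\xi|\le y/2$, with $|h(\xi)|\lesssim\delta\langle\Re\xi\rangle^{s+a}$ there. Then $\|\phi_1^h(v)-e^{-ih(D)}v\|_2\lesssim\delta$ for all $v\in\mathcal S$.
\end{lemma}
\begin{proof}
Let $\ell$ be the diameter of the set of nodes in \eqref{eq:terms}. If $\ell\ge1$, use the recursion for divided differences with the two extreme nodes. Together with Cauchy's estimates, this gives in all cases
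\[
|h[\xi_0,\dots,\xi_{2l}]|\lesssim\delta\,(C/y^2)^l\,\langle k_*\rangle^{s+a}/\langle\ell\rangle .
\]
Here $C$ is independent of $y$, while the implicit constant may depend on it. By Lemma~\ref{lem:expansion}, any two of the $k_i$ differ by at most $3\ell$. So if $k',k''$ are two inputs other than the largest one,
\[
\frac{\langle k_*\rangle^a}{\langle\ell\rangle}\lesssim1+\frac{\langle k'\rangle^{a/2}\langle k''\rangle^{a/2}}{\langle k'-k''\rangle}.
\]
The sum of the right-hand side against $|\hat v_{k'}||\hat v_{k''}|$ is $O(\|v\|_{H^s}^2)$. This follows from the Cauchy--Schwarz inequality, because $4s-2a>1$. Young's inequality now gives $\|X_h^{(l)}(v)\|_2\lesssim\delta(C/y^2)^l\|v\|_{H^s}^{2l+1}$. For large $y$ the sum over $l$ is $O(\delta)$ on $\mathcal S$, and Duhamel's formula applies.
\end{proof}

We fix this $y$ and put $\varpi(\xi)=\min\{1,\delta\langle\xi\rangle^{s+a}\}$.

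\begin{lemma}\label{lem:interpolation}
Let $N\ge L$, and let $(\theta_k)_{k\in\Z}$ be real with $|\theta_k|\lesssim\varpi(k)$. There is a symbol $h$ as in Lemma~\ref{lem:almostlinear} such that $|h(k)-\theta_k|\lesssim\delta$ for $|k|\le N$ and $\phi_1^h$ is a composition of $O(N)$ B\"acklund maps.
\end{lemma}
\begin{proof}
Choose an integer $J$ with $2J>s+a+1$, and set
\[
\psi=\mathcal D^J\frac{2y}{\xi^2+y^2},\qquad(\mathcal D\chi)(\xi)=2\chi(\xi)-\chi(\xi+\tfrac12)-\chi(\xi-\tfrac12).
\]
Then $|\psi|+|\psi'|\lesssim\langle\Re\xi\rangle^{-2J-2}$ in the strip $|\Im\xi|\le y/2$. By Poisson summation,
\[
\sum_k\psi(k)e^{-ikx}=2\pi\sum_je^{-y|x+2\pi j|}\Big(4\sin^2\frac{x+2\pi j}4\Big)^J>0 .
\]
This function is $C^{2J}$, so its reciprocal has Fourier coefficients $O(\langle k\rangle^{-2J})$. Also $\varpi(j)\lesssim\langle\xi-j\rangle^{s+a}\varpi(\xi)$ for real $\xi$. Hence convolution with $(\psi(k))_k$ is an isomorphism, uniformly in $\tau$, of the space of real sequences with norm $\sup_k|c_k|/\varpi(k)$.

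For a positive integer $n_0$, let
\[
h_c(\xi)=\sum_{j\in\Z}n_0\int_0^{c_j/n_0}\psi(\xi-j-\theta)\,d\theta .
\]
Since $\varpi\le1$, the map $c\mapsto(h_c(k))_k-\psi*c$ has Lipschitz constant $O(1/n_0)$ on any fixed ball of this space. It vanishes at $0$. So for a large $n_0$, independent of $\tau$, the contraction principle gives $c$ with $h_c(k)=\theta_k$ for all $k$ and $|c_j|\lesssim\varpi(j)$.

Let $h$ be the part of the sum with $|j|\le2N$. Then $|h(\xi)|\lesssim\varpi(\Re\xi)$ in the strip, and $|h(k)-\theta_k|\lesssim N^{-2J-1}\le\delta$ for $|k|\le N$. Each summand is a sum of $4^Jn_0$ symbols of the form \eqref{eq:segment}. Propositions~\ref{prop:flows} and~\ref{prop:backlund} give the last claim.
\end{proof}

\begin{theorem}[Global error of the corrected method]\label{thm:corrected}
Let $s>\frac12$, $2p\ge s+1$, $R>0$ and $M_0<M_*$. For every $0<\tau<\tau_0$ and $t_*=n\tau\le1$ there is a composition $\mathcal C$ of at most $C\tau^{-1}$ B\"acklund maps such that $\Theta=\mathcal C\circ\Psi_\tau^n$ has the following properties.
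\begin{enumerate}
\item[(i)] $\Theta$ is symplectic on $\B$, commutes with $\phi_t$, and preserves the sets $\Ocal(u)$ and all $I_j$.
\item[(ii)] For all $u_0$ with $\|u_0\|_{H^s}\le R$ and $\M(u_0)=M_0$, and all $j\ge0$,
\[
\|\Theta^j(u_0)-u(jt_*)\|_2\le C\,j\,\tau^{\frac p{p+1}\min\{s,\frac{s+1}2\}} .
\]
\end{enumerate}
The constant $C$ depends only on $\varepsilon,M_*,p,s$ and $R$.
\end{theorem}
\begin{proof}
For $\tau$ bounded away from zero, take $\mathcal C$ to be the identity. Otherwise let $\theta_k\in(-\pi,\pi]$ be congruent to $-t_*\Omega(k)$ modulo $2\pi$. For $|k|\le L$ we have $|\Omega(k)|\lesssim(|k|/L)^{2p}$. Hence $|\theta_k|\lesssim\varpi(k)$ for all $k$. Apply Lemma~\ref{lem:interpolation} with $N=L^{(s+a)/s}\le L^2\le\tau^{-1}$, and put $\mathcal C=\phi_1^h$. Then $\Theta$ is the time-one flow of the admissible symbol $h+t_*f_\tau$, which gives (i).

For $v\in\mathcal S$, Lemmas~\ref{lem:almostlinear} and~\ref{lem:normalform} give, in $L^2$,
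\[
\Theta(v)=e^{-i(h+t_*\Omega)(D)}\phi_{t_*}(v)+O(\delta)=\phi_{t_*}(v)+O(\delta+N^{-s}),
\]
and $N^{-s}=\delta$. Since $\Theta$ commutes with $\phi_t$,
\[
\Theta^j(u_0)-\phi_{jt_*}(u_0)=\sum_{i=0}^{j-1}\big(\Theta(v_i)-\phi_{t_*}(v_i)\big),\qquad v_i=\Theta^i\big(\phi_{(j-1-i)t_*}(u_0)\big)\in\mathcal S .
\]
As $\delta=\tau^{(s+a)p/(2p+2)}$, this proves (ii).
\end{proof}

With $t_*$ close to $1$, the corrected method uses $O(\tau^{-1})$ stages per unit time, like \eqref{eq:scheme}, and its error is linear in time. For large $p$ it reaches every order below $s$ when $\frac12<s\le1$. We have not optimised the constants, which deteriorate quickly with $R$.

\section{Sharpness and higher dimensions}\label{sec:sharp}
\begin{example}[Plane waves]\label{ex:sharp}
\normalfont Let $u_0=\beta e^{ikx}$ with small $\beta>0$. By Lemma~\ref{lem:expansion}, every flow $\phi_t^f$ rotates $u_0$ at a constant speed. By \eqref{eq:defect} with $\theta=q$,
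\[
u^n=e^{-it_n\mu}u(t_n),\qquad\mu=e_\tau(k)+O(\beta^2\tau^p\langle k\rangle^{2p}).
\]
First take $k=\lfloor|c_*|^{-1/q}L\rfloor$ and $\beta=L^{-s}$. Then $\|u_0\|_{H^s}\lesssim1$, and $|\mu|\to1$ as $\tau\to0$ by \eqref{eq:F}. At $t_n\approx1$ the $H^r$ error is therefore at least a constant times $L^{r-s}=\tau^{p(s-r)/q}$. Next take $k=1$ and a fixed small $\beta$. Then $|\mu|$ is comparable to $\tau^p$, and the error is comparable to $t_n\tau^p$ as long as $|\mu|t_n\le1$. So neither the rate nor the linear growth in \eqref{eq:main} can be improved.
\end{example}

The linearisation of $\Psi_\tau$ at zero is a rational function of the Laplacian, as it is for every Runge--Kutta method. In higher dimensions no such method can have the properties of Theorem~\ref{thm:structure}. The argument is in the spirit of \cite{GM,ZSch}.

\begin{proposition}\label{prop:higher}
Consider the cubic NLSE on $\T^d$ with $d\ge2$, $\varepsilon\ne0$ and $s>d/2$. Let $\Psi$ be a $C^1$ map from a neighbourhood of $0$ in $H^s$ to $H^s$. Suppose that $\Psi(0)=0$ and that $d\Psi(0)=\mathsf R(-\Delta)$ for a rational function $\mathsf R$. If $\Psi$ is symplectic and preserves the energy, then $\mathsf R$ is constant.
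\end{proposition}
\begin{proof}
Symplecticity gives $|\mathsf R(|k|^2)|=1$, so $d\Psi(u)$ is invertible for small $u$. Let $X$ be the NLSE vector field. For small smooth $u$ and all $w\in H^s$,
\[
\omega(d\Psi\,X(u),d\Psi\,w)=2d\E(u)[w]=2d\E(\Psi(u))[d\Psi\,w]=\omega(X(\Psi(u)),d\Psi\,w).
\]
Hence $d\Psi\,X=X\circ\Psi$. By uniqueness of $H^s$ solutions, $\Psi$ commutes with $\phi_{2\pi}$ on small smooth data. Duhamel's formula gives $\phi_{2\pi}(v)=v+\mathcal F(v)+O(\|v\|_{H^s}^5)$, where
\[
\widehat{\mathcal F(v)}_k=-2\pi i\varepsilon\sum_{\substack{k_0-k_1+k_2=k\\|k_0|^2-|k_1|^2+|k_2|^2=|k|^2}}\hat v_{k_0}\overline{\hat v_{k_1}}\hat v_{k_2}.
\]
Subtract $\Psi(\beta v)$ from both sides of $\Psi(\phi_{2\pi}(\beta v))=\phi_{2\pi}(\Psi(\beta v))$, divide by $\beta^3$ and let $\beta\to0$. This gives $\mathsf R(-\Delta)\mathcal F(v)=\mathcal F(\mathsf R(-\Delta)v)$.

Take $v=1+e^{ijx_1}+e^{ilx_2}$ with integers $j,l\ge1$. Comparing the coefficients of $e^{i(jx_1+lx_2)}$, we find
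\[
\mathsf R(j^2+l^2)\,\mathsf R(0)=\mathsf R(j^2)\,\mathsf R(l^2).
\]
Since $|\mathsf R(\infty)|=1$, letting $j\to\infty$ gives $\mathsf R(l^2)=\mathsf R(0)$ for all $l$. So $\mathsf R$ is constant.
\end{proof}

\section{Conclusions}\label{sec:conclusions}
For the cubic Schr\"odinger equation on the circle, a convergent time discretisation can be symplectic and preserve every conservation law of the hierarchy, at any even order and for rough data of any size. The methods constructed here commute with the exact flow, and their error grows only linearly for all time.

The results have two limitations. First, they concern the time discretisation with exactly solved stages. Errors from spatial truncation or rounding leave the set $\Ocal(u_0)$. Proposition~\ref{prop:stability} controls them on bounded time intervals, but in the focusing case the instabilities of the equation may amplify them over long times. Second, on bounded intervals the non-conservative methods of \cite{CLWY,LWW} reach higher orders than Theorem~\ref{thm:corrected} for data in $H^s$ with $s<1$ and for data in $H^2$. We leave open whether those orders are compatible with preserving the whole hierarchy, and whether a fully discrete method can have linear error growth for all data.

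\end{document}
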